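\documentclass[reqno, 10pt, a4paper]{amsart}

\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\DO}{DO}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\O{\mathcal{O}}
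\def\Cc{\mathcal{C}}
\def\Ec{\mathcal{E}}
\def\Hc{\mathcal{H}}
\def\Jc{\mathcal{J}}
\def\Mc{\mathcal{M}}
\def\dR{\mathrm{dR}}
\def\et{\text{\rm\'et}}
\def\cer{\bar\kappa}

\begin{document}

\title{Hyperelliptic reduction and the Ceresa cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a non-hyperelliptic curve of genus $g\ge 3$ over a discrete valuation field of characteristic $0$. We prove that if $C$ has good hyperelliptic reduction, then its Ceresa cycle has infinite order modulo algebraic equivalence, subject to an explicit ramification condition. The condition is automatic in residue characteristic $0$ and at unramified odd primes. Nothing is assumed about the endomorphisms of the Jacobian. The proof determines the exact valuation of a $p$-adic period of the cycle. For plane quartics, the result becomes a test on the valuations of the invariants. We apply it to the Cartan modular curve of level $13$ and to nineteen plane quartics over $\Q$ with complex multiplication.
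\end{abstract}

\maketitle

\section{Introduction and main results}

Throughout, $K$ is a field of characteristic $0$ with a discrete valuation $v$ such that $v(K^*)=\Z$. We write $\O$ for its ring of integers and $p\ge 0$ for the residue characteristic. If $p>0$ we put $e=v(p)$. When we enlarge $K$, we extend $v$ without rescaling it. Consider a smooth projective geometrically connected curve $C/K$ of genus $g\ge 3$, with Jacobian $J$. This article relates the following two notions.
\begin{itemize}
\item The curve $C$ has \emph{good hyperelliptic reduction} if it is the generic fiber of a smooth proper $\O$-curve with hyperelliptic special fiber. We add the word \emph{potentially} if this holds over a finite extension of $K$.
\item Embed $C$ in $J$ over $\bar K$, and let $C^-$ be its image under $[-1]$. The \emph{Ceresa cycle} $C-C^-$ is homologically trivial. We denote by $\cer(C)$ its class in $\Griff_1(J_{\bar K})\otimes\Q$, where $\Griff_1$ is the group of homologically trivial $1$-cycles modulo algebraic equivalence. This class does not depend on the base point.
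\end{itemize}
The class $\cer(C)$ vanishes for hyperelliptic curves, and Ceresa \cite{Cer} proved that it is nonzero for a very general complex curve. His theorem does not decide the case of any given curve, and we look for a criterion which does.

For plane quartics, Lercier, Liu, Lorenzo Garc\'ia and Ritzenthaler \cite{LLLR} showed how to recognize the primes of potentially good hyperelliptic reduction. These primes divide the discriminant although the Jacobian has potentially good reduction there. We show that a single such prime, if it is large enough, forces $\cer(C)\ne0$, and that the same holds in every genus.

\begin{example}\label{ex:13}
The modular curve $X_s(13)\simeq X_{ns}(13)$ is a plane quartic over $\Q$. Its stable reduction at $13$ is the hyperelliptic curve $y^2=x^7-1$ \cite[Ex.~5.13]{LLLR}. From this and the valuations of two invariants, we will deduce that no nonzero multiple of its Ceresa cycle is algebraically trivial (see Example~\ref{ex:13bis}).
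\end{example}

The first curve over $\Q$ for which algebraic nontriviality was proved is the Fermat quartic. Harris \cite{Har2} showed that its Ceresa cycle is not algebraically trivial, and Bloch \cite{Blo} showed that $\cer\neq0$. See \cite{Ots} for other Fermat curves and \cite{BST} for some quartics whose Jacobian is isogenous to the cube of an elliptic curve. More is known modulo rational equivalence. There is a Northcott property on a dense open subset of the moduli space \cite{GZ}, there are results for modular curves \cite{KLQY,LR}, and the algorithm of \cite{ELS} often certifies that the $\ell$-adic class has infinite order. To pass from such a certificate to algebraic equivalence one needs more information, for instance that the Galois image is large. Some further input is unavoidable: all Picard curves have $\cer=0$, while most of them have a Ceresa cycle of infinite order in the Chow group \cite{LS}. Closest in spirit to the present work are the articles of Shnidman and Sweeting \cite{SS1,SS2}, who exploit the reduction graph at primes of bad reduction. At the primes we consider, that graph is a point.

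Our criterion involves the distance from $C$ to the hyperelliptic locus $\Hc_g$ in the moduli stack $\Mc_g$ over $\Z$.

\begin{definition}\label{def:depth}
Let $C$ be non-hyperelliptic, with potentially good hyperelliptic reduction. After a finite extension of $K$, its smooth model gives a morphism $\Spec\O\to\Mc_g$, under which the ideal of $\Hc_g$ pulls back to a nonzero proper ideal $(t)$. The \emph{depth} of $C$ is $\delta(C)=v(t)\in\Q_{>0}$.
\end{definition}

Thus the smooth model is hyperelliptic modulo $t$ and modulo no smaller ideal. We set
\begin{equation}\label{eq:rho}
\rho=0\ \text{ if } p=0,\qquad \rho=2e\ \text{ if } p=2,\qquad \rho=\frac e2\ \text{ if } p=3,\qquad \rho=\frac{e}{p-3}\ \text{ if } p\ge5 .
\end{equation}

\begin{theorem}[See Section~\ref{sec:proof}]\label{th:main}
Let $C/K$ be a non-hyperelliptic curve of genus $g\ge3$ with potentially good hyperelliptic reduction. If $\delta(C)>\rho$, then $\cer(C)\ne0$.
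\end{theorem}

When the reduction is good over $K$ itself, one has $\delta(C)\ge1$. Hence \emph{a non-hyperelliptic curve over a number field with good hyperelliptic reduction at one odd unramified prime has a Ceresa cycle of infinite order modulo algebraic equivalence}. This is an analogue of the Nagell--Lutz theorem, by which a nonzero point of an elliptic curve that is $p$-adically close enough to the origin cannot be torsion.

The case $p=0$ has a geometric meaning: an irreducible family of curves with $\cer=0$ either consists of hyperelliptic curves or contains none (Corollary~\ref{cor:locus}). For $p>0$, the theorem shows that the locus $\cer=0$ is not $p$-adically dense in $\Mc_g(\bar\Q_p)$.

In genus $3$, the results of \cite{LLLR} make both hypotheses explicit. Let $I_3$ and $I_{27}$ be the Dixmier invariants of ternary quartics of degrees $3$ and $27$. The second is the discriminant, up to a power of $2$.

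\begin{theorem}[See Section~\ref{sec:quartics}]\label{th:quartic}
Suppose that $p>7$, and let $C/K:F=0$ be a smooth plane quartic with potentially good hyperelliptic reduction. Then
\[
\delta(C)=\frac1{28}\,v\big(I_{27}(F)/I_3(F)^9\big)\ \ge\ \frac1{14}.
\]
Consequently $\cer(C)\neq0$ as soon as $(p-3)\,v\big(I_{27}(F)/I_3(F)^9\big)>28e$, and in particular whenever $p>14e+3$.
\end{theorem}

Over $\Q$, any prime $p\ge19$ of potentially good hyperelliptic reduction is therefore enough. One motivation for \cite{LLLR} was to understand these primes for quartics with complex multiplication. Each of the nineteen CM quartics of \cite{KLLRSS} has such a prime, so all of them have $\cer\ne0$ (Example~\ref{ex:cm}).

Let us describe the proof. Section~\ref{sec:setup} joins $C$ to a hyperelliptic curve by an integral arc, and encodes the Ceresa cycle in a relative cohomology group. Section~\ref{sec:complex} takes place over $\C$. We integrate holomorphic $3$-forms over a small chain joining $C^-$ to $C$. The resulting periods vanish to order three along $\Hc_g$, and we find their cubic term exactly (Proposition~\ref{prop:cubic}). It is one sixth of the cube of the normal vector, with no dependence on the branch points. This is what allows us to treat every direction and every residue characteristic.

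In Section~\ref{sec:padic}, where $K$ is a finite extension of $\Q_p$, the same power series compute a linear form $\ell$ on $H^0(J,\Omega^3)$, the \emph{$p$-adic period} of the Ceresa cycle. This form is zero if $\cer(C)=0$, and Theorem~\ref{th:main} follows from a more precise statement.

\begin{theorem}[See Theorem~\ref{th:valuation}]
Let $K$ be a finite extension of $\Q_p$, and let $C$ be as in Theorem~\ref{th:main}, with $\delta(C)=v(t)>\rho$. After a finite extension of $K$ and for a suitable base point, $\ell$ maps the lattice of integral $3$-forms onto the ideal $\frac{t^3}{6}\,\O$.
\end{theorem}

Several ingredients come from earlier work. Testing algebraic equivalence against holomorphic forms goes back to Griffiths \cite{Gri}, and a $p$-adic version is used in \cite{BDP}. The first derivative of the Abel--Jacobi image of the Ceresa cycle normal to $\Hc_g$ was studied by Harris \cite{Har1}; see also \cite{CP}. That derivative vanishes on holomorphic $3$-forms, which is why we must go to the third order. Reading one solution of the Gauss--Manin equation both over $\C$ and over a $p$-adic field is a device we take from \cite{LV}.

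\section{Hyperelliptic reduction and relative cohomology}\label{sec:setup}

\subsection{Some facts on the hyperelliptic locus}

A smooth proper curve over a scheme is called hyperelliptic if it is a double cover of a smooth curve of genus $0$ over that scheme.

\begin{fact}[\cite{LL}, \cite{LK}]\label{fact:smooth}
The hyperelliptic curves form a closed substack $\Hc_g$ of $\Mc_g$, which is smooth over $\Z$ of relative dimension $2g-1$.
\end{fact}

Fix an integer $N\ge3$ invertible in $\O$. Let $S$ be the moduli scheme of genus $g$ curves with a marked point and a full level $N$ structure. It is smooth over $\Z[1/N]$, and so is the preimage $H\subset S$ of $\Hc_g$, which has codimension $g-2$.

Take a point of $H$ in characteristic $0$, with curve $y^2=f(x)$. The conormal space to $H$ at this point consists of the quadratic differentials that are anti-invariant under the hyperelliptic involution $\iota$. These are the $q(x)\,dx^2/y$ with $\deg q\le g-3$. If $\theta$ is a tangent vector to $S$ with Kodaira--Spencer class $\mathrm{KS}(\theta)$, we use Serre duality to define
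\begin{equation}\label{eq:lambda}
\lambda_\theta(q)=\big\langle \mathrm{KS}(\theta),\ q(x)\,dx^2/y\big\rangle .
\end{equation}
The map $\theta\mapsto\lambda_\theta$ identifies the normal space to $H$ with the dual of the space of polynomials of degree at most $g-3$.

\begin{lemma}\label{lem:arc}
Let $K$ be a finite extension of $\Q_p$ and let $C$ be as in Definition~\ref{def:depth}. After a finite extension of $K$, there are $t\in\O$ with $v(t)=\delta(C)$ and an arc $\gamma:\Spec\O[[z]]\to S$ with the following properties.
\begin{enumerate}[label=\emph{(\alph*)}]
\item The curve at $\gamma(t)$ is the smooth model of $C$.
\item The point $\gamma(0)$ lies in $H(\O)$. The generic fiber of its curve is $y^2=f(x)$ with $\deg f=2g+1$, marked at infinity. The forms $x^i\,dx/y$, $0\le i<g$, are an $\O$-basis of its regular differentials.
\item For $\theta=\gamma'(0)$, there is $j\in\{0,\dots,g-3\}$ such that $\lambda_\theta(x^j)\in\O^*$.
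\end{enumerate}
\end{lemma}

\begin{proof}
Enlarge $K$ so that $C$ has a smooth model $\Cc$ with a level structure, and let $t$ be as in Definition~\ref{def:depth}. By Fact~\ref{fact:smooth}, the curve $\Cc\bmod t$ lifts to a hyperelliptic curve $\Cc_0$ over $\O$, and the level structure lifts with it. Enlarging $K$ again, mark $\Cc_0$ by the closure of a Weierstrass point of its generic fiber. Reduce this section modulo $t$ and lift it to $\Cc$. We obtain points $s_0\in H(\O)$ and $s\in S(\O)$ which agree modulo $t$.

Choose formal coordinates $z_1,\dots,z_{3g-2}$ on $S_\O$ centered at $s_0$, in which $H$ is given by $z_1=\dots=z_{g-2}=0$. The coordinates of $s$ are $t\theta_i$ with $\theta_i\in\O$. By the definition of $t$, one of $\theta_1,\dots,\theta_{g-2}$ is a unit. The arc $z_i=\theta_iz$ satisfies (a).

Write $\Cc_0$ as $w^2+a(x)w=b(x)$ over $\O$, with the marked section above $x=\infty$, and put $y=2w+a(x)$. The usual basis of differentials of such an equation gives (b). The function $y$ is nonzero on the special fiber, also when $p=2$, because the double cover is separable. So the differentials $x^j\,dx^2/y=x^jy\,(dx/y)^2$, $0\le j\le g-3$, are integral and remain linearly independent on the special fiber. They span a direct summand of the cotangent module of $S$ at $s_0$. The conormal module of $H$ is also a direct summand, with the same generic fiber, so the two coincide. Since $\theta$ takes a unit value on the conormal module, we get (c).
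\end{proof}

\subsection{A pair of varieties attached to the Ceresa cycle}\label{sec:pair}

Let $\Cc\to S$ now denote the universal curve, $\Jc$ its Jacobian, and $i:\Cc\to\Jc$ the embedding given by the marked point. The images of $i$ and $-i$ meet, so we separate them by setting
\[
X=\Jc\times\P^1,\qquad Z=Z_+\sqcup Z_-,\qquad Z_+=i(\Cc)\times\{0\},\qquad Z_-=(-i)(\Cc)\times\{\infty\}.
\]
Both $X$ and $Z$ are smooth and projective over $S$. On each fiber, $Z_+-Z_-$ is rationally equivalent to $(C-C^-)\times\{0\}$.

In de Rham cohomology relative to $S$, the maps $i^*$ and $(-i)^*$ from $H^2(\Jc)$ to $H^2(\Cc)$ are equal and surjective. The sequence of the pair therefore gives
\begin{equation}\label{eq:ext}
0\longrightarrow H^2(\Cc)\longrightarrow H^3(X,Z)\longrightarrow H^3(X)\longrightarrow0 .
\end{equation}
The same sequence exists in Betti and \'etale cohomology of the fibers in characteristic $0$. We identify $H^2_\dR(\Cc/S)$ with $\O_S$ by the trace, and put $\Ec=H^3_\dR(X,Z/S)$. This sheaf is locally free, commutes with base change, and carries the Gauss--Manin connection $\nabla$ over $\Z[1/N]$. An invariant $3$-form $\omega$ on $\Jc$ is closed and vanishes on $Z$. It thus defines a section $\tilde\omega$ of the step $F^3\Ec$ of the Hodge filtration.

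Let $s_0$ be a point of $H$ with values in $\C$ or in $\O$, whose curve $C_0$ is marked at a fixed point of $\iota$. Then $-i=i\circ\iota$, so that $i\times\mathrm{id}$ is a morphism of pairs
\[
(C_0\times\P^1,\ C_0\times\{0,\infty\})\longrightarrow (X_{s_0},Z_{s_0}).
\]
Pulling back and projecting onto the K\"unneth component $H^2(C_0)\otimes H^1(\P^1,\{0,\infty\})$ gives, with a suitable sign, a retraction
\begin{equation}\label{eq:r0}
r_0:H^3(X_{s_0},Z_{s_0})\longrightarrow H^2(C_0)
\end{equation}
of \eqref{eq:ext}. It exists in each cohomology theory, and it is integral: for $s_0\in H(\O)$, it maps $\Ec_{s_0}$ to $\O$. Over $\C$, it is $\pm(2\pi\sqrt{-1})^{-1}$ times integration over the relative cycle $i(C_0)\times[0,\infty]$.

\section{Complex periods near the hyperelliptic locus}\label{sec:complex}

In this section we work over $\C$. Fix $s_0\in H(\C)$ with curve $C_0:y^2=f(x)$, where $\deg f=2g+1$ and the marked point is at infinity. Over a small ball $U\subset S(\C)$ around $s_0$, the class of $i(C_0)\times[0,\infty]$ extends to a flat family $\Gamma_s\in H_3(X_s,Z_s)$. For a holomorphic family $\omega$ of holomorphic $3$-forms on the Jacobians, put
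\[
\varphi_\omega(s)=\frac1{2\pi\sqrt{-1}}\int_{\Gamma_s}\omega(s).
\]
This is a holomorphic function on $U$, and $\omega\mapsto\varphi_\omega$ is linear over the holomorphic functions on $U$.

Given polynomials $p_1,p_2,p_3$ of degree less than $g$, write $\mathbf p$ for the column vector $(p_1,p_2,p_3)$ and define $D$ by
\begin{equation}\label{eq:D}
\det\big(\mathbf p(x_1),\mathbf p(x_2),\mathbf p(x_3)\big)=(x_2-x_1)(x_3-x_1)(x_3-x_2)\,D(x_1,x_2,x_3).
\end{equation}
It is a symmetric polynomial of degree at most $g-3$ in each variable. For a linear form $\lambda$ on polynomials, $\lambda^{\otimes3}(D)$ is the number obtained by applying $\lambda$ in each of the three variables.

\begin{proposition}\label{prop:cubic}
The function $\varphi_\omega$ lies in the cube of the ideal of $H$. Suppose that $\omega(s_0)$ is the exterior product of the three forms $p_k(x)\,dx/y$. Then, for every formal arc $\gamma$ through $s_0$ with tangent vector $\theta$,
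\[
\varphi_\omega(\gamma(z))=\pm\frac16\,\lambda_\theta^{\otimes3}(D)\,z^3+O(z^4).
\]
In particular, for $\mathbf p=(x^j,x^{j+1},x^{j+2})$ the coefficient of $z^3$ is $\pm\lambda_\theta(x^j)^3/6$.
\end{proposition}

The sign depends only on conventions. By linearity we may assume that $\omega=\omega_1\wedge\omega_2\wedge\omega_3$, where the $\omega_k$ are holomorphic families of differentials which do not depend on the marked point, and $\omega_k(s_0)=p_k\,dx/y$.

\subsection{An integral formula}

Choose diffeomorphisms $\psi_s:C_0\to C_s$ depending smoothly on $s\in U$, with $\psi_{s_0}=\mathrm{id}$. Put $a=i\circ\psi_s:C_0\to J_s$. The map $a+a\circ\iota$ is zero at $s=s_0$. So we can write
\[
a+a\circ\iota=\exp(2a^+),\qquad a^+:C_0\to\Lie J_s,
\]
with $a^+$ continuous in $s$ and zero at $s_0$. The function $a^+$ is $\iota$-invariant. The map
\[
(\tau,P)\longmapsto\Big(a(P)+\exp\big((\tau-1)a^+(P)\big),\ \frac{1-\tau}{1+\tau}\Big),\qquad (\tau,P)\in[-1,1]\times C_0,
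\]
sends $\tau=1$ into $Z_+$ and $\tau=-1$ into $Z_-$. It varies continuously with $s$, and hence represents $\pm\Gamma_s$.

Put $a_k^+=\omega_k(a^+)$ and $da_k^-=\psi_s^*\omega_k-da_k^+$. The pull-back of $\omega_k$ by the map above is $da_k^-+\tau\,da_k^++a_k^+\,d\tau$. Integrating over $\tau$, we find
\begin{equation}\label{eq:integral}
2\pi\sqrt{-1}\,\varphi_\omega(s)=\pm2\int_{C_0}\ \sum_{\mathrm{cyc}}a_1^+\Big(da_2^-\wedge da_3^-+\frac13\,da_2^+\wedge da_3^+\Big),
\end{equation}
where the sum is over the cyclic permutations of the indices.

Moving the marked point adds a constant to each $a_k^+$ and changes nothing else. This leaves \eqref{eq:integral} unchanged, because $\int da_2^+\wedge da_3^+=0$ and $\int da_2^-\wedge da_3^-=\int_{C_s}\omega_2\wedge\omega_3=0$. Thus $\varphi_\omega$ is a function on the deformation space of the unmarked curve.

\subsection{A residue computation}

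Let $n$ be a linear form on $\C[x]$ with $n(x^j)=0$ for $j>g-3$. Put
\begin{equation}\label{eq:hG}
h(x)=\sum_{j=0}^{g-3}n(x^j)\,x^{-j-1},\qquad G=h\,\mathbf p .
\end{equation}
Let $B$ be the part of the vector of Laurent polynomials $G$ made of the negative powers of $x$. A prime denotes $d/dx$.

\begin{lemma}\label{lem:residue}
The coefficient of $x^{-1}$ in $T=2\det(B,B',G)-\det(B,G',G)$ is $n^{\otimes3}(D)$.
\end{lemma}

\begin{proof}
We expand rational functions at $x=\infty$. With $n$ acting on an auxiliary variable $x_k$, we have
\[
h=n\Big(\frac1{x-x_k}\Big),\qquad B=n\Big(\frac{\mathbf p(x_k)}{x-x_k}\Big).
\]
From \eqref{eq:D} we get
\[
\det(B,B',G)=-\,n^{\otimes3}\Big(\frac{(x_2-x_1)\,D(x_1,x_2,x)}{(x-x_2)(x-x_3)}\Big),
\]
and the right side is unchanged if $x_2$ and $x_3$ are exchanged. Differentiating \eqref{eq:D} gives $\det(\mathbf p(x_1),\mathbf p(x),\mathbf p'(x))=(x-x_1)^2D(x_1,x,x)$, whence
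\[
\det(B,G',G)=h^2\det(B,\mathbf p',\mathbf p)=-\,n^{\otimes3}\Big(\frac{(x-x_1)\,D(x_1,x,x)}{(x-x_2)(x-x_3)}\Big).
\]
Therefore $T=n^{\otimes3}\big(W(x)/((x-x_2)(x-x_3))\big)$, where
\[
W(x)=(x-x_1)D(x_1,x,x)-(x_2-x_1)D(x_1,x_2,x)-(x_3-x_1)D(x_1,x_3,x).
\]
The coefficient of $x^{-1}$ in this fraction is $(W(x_3)-W(x_2))/(x_3-x_2)$. Writing $D$ for $D(x_1,x_2,x_3)$, we have $W(x_2)=-(x_3-x_1)D$ and $W(x_3)=-(x_2-x_1)D$. So the coefficient is $D$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cubic}}

We evaluate \eqref{eq:integral} along Schiffer variations supported at infinity.

\medskip
\textbf{Step 1.} \textsl{A family in each normal direction.}
Choose $R$ larger than the absolute values of the roots of $f$. The set $\Delta=\{|x|>R\}\subset C_0$, including the point at infinity, is a disc. With $h$ as in \eqref{eq:hG}, the vector field $\xi=h(x)\,y\,\partial/\partial x$ is holomorphic on $\Delta\setminus\{\infty\}$ and is anti-invariant under $\iota$. Let $\Phi_z$ be its flow at a small complex time $z$.

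Glue $\{|x|<4R\}$ to $\Delta$ by identifying a point $P$ of the first set with the point $\Phi_z(P)$ of the second. This gives a holomorphic family of curves $C_z$, marked at $\infty\in\Delta$. Its Kodaira--Spencer class at $z=0$ is represented by $\pm\xi$. Since $x$ has a double pole at infinity, the linear form \eqref{eq:lambda} of this family is
\begin{equation}\label{eq:ln}
\lambda(q)=\pm\Res_\infty\big(h\,q\,dx\big)=\mp2\,n(q).
\end{equation}
As $n$ varies, we obtain every normal vector.

Let $\chi:C_0\to[0,1]$ be a smooth function of $|x|$, equal to $1$ near $\{|x|\le2R\}$ and to $0$ near $\{|x|\ge3R\}$. Define $\psi_z:C_0\to C_z$ to be the inclusion in the first chart on $\{|x|\le 2R\}$, and to be $P\mapsto\Phi_{z\chi(P)}(P)\in\Delta$ on $\{|x|\ge2R\}$. For small $z$ this is a diffeomorphism. It is holomorphic outside the annulus $\mathbb A=\{2R\le|x|\le3R\}$, so the integrand of \eqref{eq:integral} is supported in $\mathbb A$.

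\medskip
\textbf{Step 2.} \textsl{The integrand on the annulus.}
Let $u_z:\Delta\to\C^3$ be the primitive, vanishing at infinity, of the forms $(\omega_1,\omega_2,\omega_3)$ of $C_z$. For $c\in[0,1]$ and $P$ near $\mathbb A$, put
\[
A(z,c,P)=u_z(\Phi_{zc}(P)).
\]
This function is holomorphic in $z$ and $P$. Let $A^+$ and $A^-$ be its even and odd parts under $P\mapsto\iota P$. On $\mathbb A$, the vectors $(a_k^+)$ and $(da_k^-)$ are $A^+(z,\chi(P),P)$ and the differential of $A^-(z,\chi(P),P)$.

We have $\partial_cA=z\,\xi A$, and $\xi$ exchanges even and odd functions. So $\partial_cA^\pm=z\,\xi A^\mp=z\,hy\,(A^\mp)'$. The integrand of \eqref{eq:integral} is therefore $dx\wedge d\chi$ times
\[
\det\big(A^+,(A^-)',\partial_cA^-\big)+\frac13\det\big(A^+,(A^+)',\partial_cA^+\big)
=-\frac23\,z\,\det\big(A^+,(A^+)',\xi A^-\big),
\]
evaluated at $c=\chi(P)$. For fixed $c$ this expression is holomorphic in $P$. Its integral against $dx$ along the circle $\{|x|=r\}\subset C_0$ does not depend on $r$, and Fubini's theorem gives
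\begin{equation}\label{eq:annulus}
2\pi\sqrt{-1}\,\varphi_\omega(C_z)=\pm\frac43\,z\int_0^1dc\oint\det\big(A^+,(A^+)',\xi A^-\big)\,dx .
\end{equation}

\medskip
\textbf{Step 3.} \textsl{The leading term.}
The primitive $u_0$ is odd and $\xi u_0=G$. Hence
\[
\xi A^-=G+O(z),\qquad A^+=z\,E(c,x)+O(z^2),\qquad \partial_cE=G .
\]
At $c=0$, the function $A^+$ is the even part of $u_z$. It is a holomorphic function of $x$ for $|x|>R$ and vanishes at infinity. At $c=1$, it agrees near $|x|=2R$ with $(a_k^+)$, which is holomorphic and $\iota$-invariant on $\{|x|\le2R\}$. It thus extends to a holomorphic function of $x$ on the disc $|x|\le2R$.

So $E(0,x)$ involves only negative powers of $x$, and $E(1,x)=E(0,x)+G$ involves only non-negative ones. This forces $E=cG-B$, and therefore
\[
\int_0^1\det(E,E',G)\,dc=\det(B,B',G)-\frac12\det(B,G',G)=\frac T2 .
\]
The contour in \eqref{eq:annulus} covers a circle of the $x$-line twice. Lemma~\ref{lem:residue} and \eqref{eq:ln} now give
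\begin{equation}\label{eq:schiffer}
\varphi_\omega(C_z)=\pm\frac43\,n^{\otimes3}(D)\,z^3+O(z^4)=\pm\frac16\,\lambda^{\otimes3}(D)\,z^3+O(z^4).
\end{equation}

\medskip
\textbf{Step 4.} \textsl{Arbitrary arcs.}
Let $s\in U$ be another hyperelliptic curve, marked at the continuation of our Weierstrass point. The cycles $i(C_s)\times[0,\infty]$ vary continuously with such $s$, so they represent $\Gamma_s$. Steps 1--3 therefore apply to the same function $\varphi_\omega$ at every hyperelliptic curve near $C_0$.

Thus, at each of these curves and for each normal vector, there is an arc with this normal vector along which $\varphi_\omega=O(z^3)$. It follows in turn that $\varphi_\omega$ vanishes on $H$, that its linear term in the normal coordinates vanishes, and that its quadratic term vanishes. So $\varphi_\omega$ lies in the cube of the ideal of $H$. Along any formal arc through $s_0$, the coefficient of $z^3$ then depends only on the normal vector of the arc, and it is given by \eqref{eq:schiffer}. Finally, $D=(x_1x_2x_3)^j$ when $\mathbf p=(x^j,x^{j+1},x^{j+2})$. \qed

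\section{The $p$-adic period and algebraic equivalence}\label{sec:padic}

Until Section~\ref{sec:proof}, $K$ is a finite extension of $\Q_p$. We denote by $q$ the cardinality of its residue field and by $K_0$ its maximal unramified subfield. \'Etale cohomology is taken over $\bar K$ with coefficients in $\Q_p$.

\subsection{Some results from $p$-adic Hodge theory}

We use the crystalline comparison theorem in the following form.

\begin{theorem}[{\cite[\S\S V--VI]{Fal}, \cite{Bei}, \cite[\S2]{BO}}]\label{th:comparison}
Let $S$ be a smooth $\Z_p$-scheme, $X\to S$ a smooth projective morphism, and $Z\subset X$ a closed subscheme smooth over $S$.
\begin{enumerate}[label=\emph{(\alph*)}]
\item For $s\in S(\O)$, the representation $H^m_\et(X_s,Z_s)$ is crystalline, and there is a filtered isomorphism
\[
D_{\mathrm{cris}}\big(H^m_\et(X_s,Z_s)\big)\otimes_{K_0}K\simeq H^m_\dR(X_s,Z_s)\otimes_\O K .
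\]
It is functorial in the pair and compatible with its long exact sequence. The right side thus carries a $K$-linear $q$-power Frobenius.
\item If $s,s'\in S(\O)$ have the same reduction, the Taylor series of the Gauss--Manin connection converges to an isomorphism between the spaces attached to $s$ and $s'$, which commutes with Frobenius.
\end{enumerate}
\end{theorem}

Blowing up $Z$ turns it into a smooth relative divisor, which is the setting of \cite{Fal}. We will also use the theorem of Katz and Messing \cite{KM}: when $Z$ is empty, the eigenvalues of Frobenius are algebraic numbers all of whose complex absolute values equal $q^{m/2}$.

Return to the pair $(X,Z)$ of Section~\ref{sec:pair}, and let $s\in S(\O)$. The outer terms of \eqref{eq:ext} have weights $2$ and $3$. Hence the de Rham sequence has a unique retraction $r_s:\Ec_s\otimes K\to H^2_\dR(\Cc_s)\otimes K=K$ which commutes with Frobenius.

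\begin{definition}
The \emph{$p$-adic period} of the Ceresa cycle at $s$ is the linear form
\[
\ell_s:H^0(\Jc_s,\Omega^3)\longrightarrow K,\qquad \ell_s(\omega)=r_s(\tilde\omega).
\]
\end{definition}

Its formation commutes with finite extensions of $K$.

\begin{proposition}\label{prop:vanish}
Let $s\in S(\O)$ and let $C$ be the generic fiber of $\Cc_s$. If $\cer(C)=0$, then $\ell_s=0$.
\end{proposition}

\begin{proof}
Write $V=H^3_\et(X_s)$. By Poincar\'e duality and \cite[\S9]{Jan}, the class of \eqref{eq:ext} in $\Ext^1(V,\Q_p(-1))$ is, up to sign, the \'etale Abel--Jacobi image of $Z_+-Z_-$. The Abel--Jacobi map factors through rational equivalence and commutes with correspondences.

Assume $\cer(C)=0$. After a finite extension of $K$, a nonzero multiple of $Z_+-Z_-$ is rationally equivalent to the image, under a correspondence, of a divisor of degree $0$ on a smooth projective curve $Y$. This correspondence induces a map $V\to H^1_\et(Y)(-1)$, and the extension \eqref{eq:ext} is a pull-back along it. If $V'$ is the kernel of this map, the inclusion of $V'$ in $V$ therefore lifts to a Galois equivariant map
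\[
\sigma:V'\longrightarrow H^3_\et(X_s,Z_s).
\]

The representation $V'$ is crystalline, being contained in $V$. Put $M=D_{\mathrm{cris}}(V')\otimes_{K_0} K$. The representation $H^1_\et(Y)(-1)$ is de Rham, whatever the reduction of $Y$, and the step $F^3$ of its Hodge filtration is zero. So $M$ contains $F^3H^3_\dR(X_s)$, and in particular every $\omega\in H^0(\Jc_s,\Omega^3)$.

The map $\sigma$ induces a map $M\to\Ec_s\otimes K$ which respects the filtration and Frobenius. Both $\sigma(\omega)$ and $\tilde\omega$ lie in $F^3$ and lift $\omega$. They are equal, because $F^3H^2_\dR(C)=0$. Finally, $r_s\circ\sigma$ is a Frobenius equivariant map from a space of weight $3$ to a space of weight $2$, so it is zero. Thus $\ell_s(\omega)=r_s(\sigma(\omega))=0$.
\end{proof}

\subsection{The valuation of the period}

\begin{theorem}\label{th:valuation}
Let $C$ be a non-hyperelliptic curve over a finite extension of $\Q_p$, with potentially good hyperelliptic reduction and $\delta(C)>\rho$. Take $t$ and $\gamma$ as in Lemma~\ref{lem:arc}, and put $s=\gamma(t)$. Then
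\[
\ell_s\big(H^0(\Jc_s,\Omega^3)\big)=\frac{t^3}{6}\,\O .
\]
\end{theorem}

\begin{proof}
Put $s_0=\gamma(0)$. Let $\omega$ be an invariant $3$-form on $\Jc$ over an affine neighborhood in $S_\O$ of the common reduction of $s$ and $s_0$. Its value at either one of these two points can be prescribed. Pull $\Ec$ back along $\gamma$ and set
\[
c_k=r_0\Big(\big(\nabla_{\partial/\partial z}^{\,k}\,\tilde\omega\big)\big|_{z=0}\Big).
\]
The connection, the section $\tilde\omega$ and the retraction \eqref{eq:r0} are all integral, so $c_k\in\O$.

The series $\sum c_kz^k/k!$ is the value on $\tilde\omega$ of the horizontal linear form that extends $r_0$. Choose a field embedding of $K$ into $\C$. This horizontal form becomes $\pm(2\pi\sqrt{-1})^{-1}$ times integration over the flat family $\Gamma$. So the series is $\pm\varphi_\omega(\gamma(z))$. By Proposition~\ref{prop:cubic}, we have
\[
c_0=c_1=c_2=0 .
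\]
Moreover, take $j$ as in Lemma~\ref{lem:arc}(c) and choose $\omega(s_0)$ to be the exterior product of $x^j\,dx/y$, $x^{j+1}\,dx/y$ and $x^{j+2}\,dx/y$. This form is integral by Lemma~\ref{lem:arc}(b), and $c_3=\pm\lambda_\theta(x^j)^3$ is then a unit.

We now read the same series $p$-adically. The retraction $r_0$ commutes with Frobenius by functoriality. Indeed, it is a pull-back followed by the projection onto the anti-invariant part for the inversion of $\P^1$. By Theorem~\ref{th:comparison}(b), its composite with the parallel transport from $s$ to $s_0$ is a Frobenius equivariant retraction at $s$, hence equals $r_s$. Therefore
\begin{equation}\label{eq:series}
\ell_s(\omega(s))=\sum_{k\ge3}c_k\frac{t^k}{k!}=\frac{t^3}{6}\Big(c_3+\sum_{k\ge4}c_k\,\frac{6\,t^{k-3}}{k!}\Big).
\end{equation}
The series converges because $v(t)>\rho\ge e/(p-1)$.

It remains to check that $v(k!/6)\le(k-3)\rho$ for all $k\ge4$. We use the bound $v(k!)\le e(k-1)/(p-1)$.
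\begin{itemize}
\item If $p=2$, then $v(k!/6)\le e(k-2)\le2e(k-3)$.
\item If $p=3$, then $v(k!/6)\le e(k-3)/2$.
\item If $p\ge5$, then $v(k!/6)=0$ for $k<p$, while $(k-1)/(p-1)\le(k-3)/(p-3)$ for $k\ge p$.
\end{itemize}
Since $v(t)>\rho$, the last sum in \eqref{eq:series} has positive valuation. So every $\ell_s(\omega(s))$ lies in $\frac{t^3}6\O$, and our special choice of $\omega$ gives a generator.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}\label{sec:proof}

If $K$ is a finite extension of $\Q_p$, the theorem follows from Proposition~\ref{prop:vanish} and Theorem~\ref{th:valuation}. We reduce the general case to this one.

Assume that $\delta(C)>\rho$ and $\cer(C)=0$. After a finite extension of $K$, the curve comes from a point $s\in S(\O)$. Replace $S$ by an affine open subset containing $s$. Let $b_1,\dots,b_m$ generate its coordinate ring over $\Z[1/N]$, and let $n_1,\dots,n_l$ generate the ideal of $H$.

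Let $\Sigma\subset S_\Q$ be the Zariski closure of the image of $\Spec K$. It is irreducible and is not contained in $H$. The vanishing of $\cer$ is unaffected by field extensions and is preserved by specialization \cite[Lem.~2.1 and~2.2]{LS}. So $\cer=0$ at every geometric point of $\Sigma$.

Suppose first that $p>0$, and write $\delta(C)/e=\alpha/\beta$ with positive integers $\alpha,\beta$. Consider the following conditions on a point $P$:
\[
P\in \Sigma\setminus H,\qquad v(b_i(P))\ge0\ \text{ for all } i,\qquad v\big(n_j(P)^\beta\big)\ge v(p^\alpha)\ \text{ for all } j .
\]
They have a solution in $\bar K$. The theory of algebraically closed, nontrivially valued fields of characteristic $0$ and residue characteristic $p$ is complete \cite{Rob}, so they also have a solution in $\bar\Q_p$. This solution is a non-hyperelliptic curve over a finite extension of $\Q_p$. It has $\cer=0$, and good hyperelliptic reduction of depth at least $(\alpha/\beta)\,v(p)$. This contradicts the case already proved.

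Suppose now that $p=0$. Then $\O$ contains $\Q$, and the reduction of $s$ lies in $\Sigma\cap H$. So $\Sigma\cap H$ has a point $P_0$ over $\bar\Q$. Choose a prime $p'\ge5$ not dividing $N$ at which $P_0$ is integral, and embed $\bar\Q$ in $\bar\Q_{p'}$. Since $\Sigma\setminus H$ is open and Zariski dense in $\Sigma$, its points are $p'$-adically dense in $\Sigma(\bar\Q_{p'})$. Those which are close to $P_0$ are integral and have arbitrarily large depth. This is again a contradiction. \qed

\medskip
Let $V_g^{\mathrm{alg}}\subset\Mc_g(\C)$ be the locus where $\cer=0$. It is a countable union of closed subvarieties \cite{LS}.

\begin{corollary}\label{cor:locus}
An irreducible subvariety of $V_g^{\mathrm{alg}}$ which meets the hyperelliptic locus is contained in it.
\end{corollary}

\begin{proof}
The class $\cer$ vanishes at a very general point of the subvariety, hence at its generic point and at all specializations of that point. If the subvariety met the hyperelliptic locus without being contained in it, there would be an arc $\Spec\C[[z]]\to\Mc_g$ inside it with hyperelliptic special fiber and non-hyperelliptic generic fiber. This is excluded by Theorem~\ref{th:main} for $K=\C((z))$.
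\end{proof}

\section{The case of plane quartics}\label{sec:quartics}

\subsection{The depth in terms of invariants}

Assume $p\ne2$. By \cite[Thm.~1.4]{LLLR}, a smooth plane quartic has good hyperelliptic reduction exactly when it has a \emph{good toggle model}
\[
Q^2+t^2G=0,\qquad v(t)>0 .
\]
Here $Q$ and $G$ are integral ternary forms of degrees $2$ and $4$, whose reductions define a smooth conic and a quartic meeting it transversally. The smooth model of the curve is then
\begin{equation}\label{eq:toggle}
\Cc:\qquad w^2+G=0,\qquad tw=Q
\end{equation}
in the weighted projective space $\P(1,1,1,2)$ over $\O$.

\begin{lemma}\label{lem:toggle}
The depth of a quartic with a good toggle model $Q^2+t^2G=0$ is $v(t)$.
\end{lemma}

\begin{proof}
Modulo $t$, the curve \eqref{eq:toggle} is a double cover of the smooth conic $Q=0$. So the depth is at least $v(t)$.

For the other inequality, consider the multiplication map $\Sym^2H^0(\Omega^1)\to H^0((\Omega^1)^{\otimes2})$. It is a map between bundles of rank $6$ on $\Mc_3$, and its determinant vanishes on the reduced substack $\Hc_3$. On \eqref{eq:toggle} the canonical sheaf is $\O(1)$, and the cokernel of this map is generated by $w$ with the single relation $tw=0$. So the determinant is $t$ times a unit, and the depth is at most $v(t)$.
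\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:quartic}]
After a finite extension, $C$ has a good toggle model $F_0=Q_0^2+t^2G$ with $Q_0=x_2^2-4x_1x_3$. Let $f=G(x^2,2xz,z^2)$. This binary octic has unit discriminant, and $I_3(F_0)$ is a unit.

We use the invariants $\iota_{3i}$ of ternary quartics, of degree $3i$ for $2\le i\le7$, defined in \cite[Prop.~5.6]{LLLR}. Writing $j_i$ for the Shioda invariants and $D_{14}$ for the discriminant of binary octics, that proposition states that
\[
\iota_{3i}(F_0)\equiv t^{2i}j_i(f)\pmod{t^{2i+2}},\qquad
\frac{3^{10}}{2^{18}\,5^5}\,I_3(F_0)^5I_{27}(F_0)\equiv t^{28}D_{14}(f)\pmod{t^{30}} .
\]
The second congruence gives $v(I_{27}(F_0)/I_3(F_0)^9)=28\,v(t)$. The quotient $I_{27}/I_3^9$ does not depend on the model, so Lemma~\ref{lem:toggle} yields the formula for $\delta(C)$.

For $p>7$ the invariants $j_2,\dots,j_7$ form a homogeneous system of parameters over $\O$ \cite[\S3.3]{LLLR}. Hence some $j_i(f)$ is a unit. For this $i$, the first congruence shows that $\iota_{3i}(F)/I_3(F)^i$ has valuation $2i\,v(t)$. This quotient lies in the original field $K$, so $2i\,v(t)$ is a positive integer and $\delta(C)\ge1/14$. The last assertion now follows from Theorem~\ref{th:main}.
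\end{proof}

The reduction hypothesis of Theorem~\ref{th:quartic} is itself decided by the valuations of the invariants \cite[Thm.~1.10]{LLLR}. The whole test can therefore be run on any equation of $C$, with no extension of $K$.

\subsection{Examples}

\begin{example}
Let $p$ be an odd prime, and let $G$ be any integral quartic form congruent to $x_1^4+x_3^4$ modulo $p$. Then $(x_2^2-x_1x_3)^2+p^2G=0$ is a good toggle model of depth $1$ over $\Q_p$. All these curves have $\cer\ne0$. For $p\ge7$ one may replace $p^2$ by $p$, which gives depth $1/2$.
\end{example}

\begin{example}\label{ex:13bis}
We return to Example~\ref{ex:13}. According to \cite[Ex.~5.13]{LLLR}, the curve $X_s(13)$ has an equation for which $I_3$ is a unit at $13$ and $I_{27}$ has valuation $6$. Its depth is $6/28=3/14$, while $\rho=1/10$. Hence $\cer(X_s(13))\ne0$.
\end{example}

\begin{example}\label{ex:cm}
The nineteen quartics $X_i/\Q$ of \cite[\S5]{KLLRSS} have complex multiplication by the maximal order of a sextic field. For each of them, Table~\ref{tab:cm} gives one prime $p\ge19$ of potentially good hyperelliptic reduction, taken from \cite[Table~4]{LLLR}. By Theorem~\ref{th:quartic}, each $X_i$ has a Ceresa cycle of infinite order modulo algebraic equivalence.

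\begin{table}[htbp]
\centering
\begin{tabular}{c|cccccccccc}
$i$&1&2&3&5&6&7&8&9&10&11\\\hline
$p$&37&701&233&37&127&71&499&79&41&23
\end{tabular}

\medskip
\begin{tabular}{c|ccccccccc}
$i$&12&13&14&15&16&17&18&19&20\\\hline
$p$&5711&547&101&19&37&1229&101&43&67
\end{tabular}
\smallskip
\caption{A prime certifying that $\cer(X_i)\ne0$}\label{tab:cm}
\end{table}
\end{example}

One can also start from an abelian threefold instead of an equation.

\begin{corollary}
Let $K$ be a finite extension of $\Q_p$ with $p>2e+3$. Let $A/\O$ be a principally polarized abelian scheme of relative dimension $3$ whose geometric special fiber is the Jacobian of a smooth hyperelliptic curve. Then $A_{\bar K}$ is the Jacobian of a smooth curve $C$, and either $C$ is hyperelliptic or $\cer(C)\neq0$.
\end{corollary}

\begin{proof}
Decomposable polarizations specialize to decomposable ones, so $A_{\bar K}$ is indecomposable and is the Jacobian of a smooth curve $C$. By Serre's form of the Torelli theorem \cite{Ser}, $C$ has a model over $K$ whose Jacobian becomes isomorphic to $A_K$ over an extension of degree at most $2$. Over this extension $C$ has stable reduction. Its special fiber is smooth and hyperelliptic, again by the Torelli theorem. If $C$ is not hyperelliptic, we get $\delta(C)\ge1/2>\rho$.
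\end{proof}

For $p\ge7$ this applies to the canonical lift of any ordinary hyperelliptic Jacobian of dimension $3$ over a finite field, and such a lift has complex multiplication.

\begin{remark}
We do not know whether the thresholds \eqref{eq:rho} are optimal. They are used only to make the cubic term dominate in \eqref{eq:series}, and any divisibility of the later coefficients $c_k$ could lower them. The criterion is also only a sufficient one. It gives no information on a curve without primes of potentially good hyperelliptic reduction. Picard curves are of this kind \cite[\S4.2]{LLLR}, in agreement with the vanishing of their Ceresa classes proved in \cite{LS}.
\end{remark}

\end{document}
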